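\documentclass[oneside,english]{amsart}
\usepackage{geometry,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\oo}{\mathbf{o}}
\newcommand{\ti}{\mathrm{t}}

\begin{document}

\title[Osgood criteria for hyperbolic equations]{Osgood criteria for explosion and uniqueness in hyperbolic equations driven by multi-parameter Brownian sheets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give sharp criteria for explosion and for path-wise uniqueness in the equation $\partial_1\cdots\partial_kY=f(Y)\dot W$, driven by white noise in $k\ge2$ parameters. Both are decided by the integral $\int(r/g(r))^{2/k}\,dr/r$, taken at infinity when $g$ is the growth rate of $f$, and at zero when $g$ is its modulus of continuity. For the stochastic wave equation ($k=2$) this is Osgood's integral $\int dr/g(r)$. In particular the noise coefficient $|u|^\gamma$ causes blow-up for every $\gamma>1$, which answers a question of Mueller and Richards. Path-wise uniqueness can fail for a coefficient that is bounded away from zero and H\"older continuous of every order below one.
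\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Integration against fields of several parameters was developed in large part to solve hyperbolic equations with an irregular forcing. The model problem is
\begin{equation}\label{eq:intro}
Y(\x)=\xi(\x)+\int_0^{x_1}\cdots\int_0^{x_k}f(Y(\y))\,X(d\y),
\end{equation}
where $\xi$ carries the boundary values. For H\"older fields $X$ in the Young regime it was studied by Quer-Sardanyons and Tindel \cite{QT} when $k=2$, and by Harang \cite{Har} on hyper-cubes of any dimension, with $f\in C_b^2$. For path-wise methods below the Young regime see \cite{CG,CLO,HT}. The example behind all of this work is the Brownian sheet $X=W$, for which well-posedness with globally Lipschitz $f$ is classical \cite{Cai,CW,Wal}.

This article asks for which coefficients $f$ the Brownian equation is well posed. When $k=1$ the answer is generous. A scalar equation $dY=f(Y)dW$ never explodes, and by Yamada and Watanabe \cite{YW} it has path-wise uniqueness as soon as $f$ is $\frac12$-H\"older. When $k=2$, a rotation of the plane turns (\ref{eq:intro}) into the stochastic wave equation
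\begin{equation}\label{eq:wave}
\partial_t^2u=\partial_x^2u+\sigma(u)\dot W,
\end{equation}
and much less is known.

Mueller \cite{Mue97} proved global existence for (\ref{eq:wave}) when $\sigma$ grows at most like $|u|(\log|u|)^a$ with $a<\frac12$. Millet and Sanz-Sol\'e \cite{MS} obtained further global results for logarithmically superlinear coefficients. Blow-up caused by a drift term is treated in \cite{FN}. Whether a superlinear noise coefficient, such as $|u|^\gamma$, can cause blow-up on its own was posed as an open problem by Mueller and Richards \cite{MR}. As a first step towards this question and that of uniqueness, Gomez, Lee, Mueller, Neuman and Salins \cite{GLMNS} analyzed the ordinary equation $\ddot u=|u|^\gamma\dot B$. For (\ref{eq:wave}) itself, Han \cite{Han} proved uniqueness in law for non-degenerate coefficients of H\"older exponent above $\frac34$.

The stochastic heat equation is better understood. Its critical exponent is $\frac32$ for blow-up \cite{Mue00} and $\frac34$ for path-wise uniqueness \cite{MP,MMP}. Those results use the positivity or the smoothing of the heat flow, which the wave equation lacks. To our knowledge neither threshold was known for (\ref{eq:wave}).

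We find both thresholds, for every $k\ge2$. Suppose first that $|f(u)|$ is comparable to $g(|u|)$ for large $|u|$, where $g(r)/r$ is non-decreasing and $g(2r)\le Cg(r)$. We show in Theorem \ref{thm:explosion} that
\[
\text{solutions are global}\quad\Longleftrightarrow\quad\int^\infty\Big(\frac r{g(r)}\Big)^{2/k}\frac{dr}r=\infty,
\]
apart from the trivial case $f(\xi)\equiv0$. So the growth $|u|(\log|u|)^a$ leads to explosion exactly when $a>k/2$. Next let $\omega$ be a concave modulus of continuity. We show in Theorem \ref{thm:unique} that
\[
\text{path-wise uniqueness holds for all $f$ with modulus $C\omega$}\quad\Longleftrightarrow\quad\int_0\Big(\frac r{\omega(r)}\Big)^{2/k}\frac{dr}r=\infty.
\]
This equivalence remains true if only coefficients bounded away from zero are allowed. For $k=2$ the two conditions are Osgood's conditions for the ordinary differential equation $\dot u=\sigma(u)$. In particular there is no Yamada--Watanabe theorem for the wave equation at any H\"older exponent below one.

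Explosion and non-uniqueness both come from one lower bound on the growth of stochastic integrals. Here is the idea, informally and for $k=2$. The field $A(\x)=\int_0^{\x}f(Y)^2d\y$ is the bracket of $Y$ along \emph{both} axis-parallel lines through $\x$. A martingale accumulates little of its bracket while it is near zero. Hence most of the mass of $f(Y)^2d\y$ lies in $S_1\times S_2$, where $S_i$ is the part of the $i$-th line on which $|Y|$ is of order $\sqrt A$. The density of this mass is at most of order $g(\sqrt A)^2$, so $|S_1||S_2|\gtrsim A/g(\sqrt A)^2$. But $\partial_2A\gtrsim g(\sqrt A)^2|S_1|$, and symmetrically, which gives
\[
\partial_1\sqrt A\;\partial_2\sqrt A\gtrsim g(\sqrt A)^2.
\]
Thus $\sqrt A$ should grow along the diagonal at least as fast as a solution of $\dot r=cg(r)$. The constants in this reasoning are random. To handle them without loss we estimate the expected \emph{volume} of the region where the running maximum lies between two consecutive powers of two.

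The sufficiency of the two integral conditions uses known methods. Global existence is proved by truncation and moment bounds, as in \cite{MS}. Uniqueness reduces to a Volterra inequality of the kind studied by Gripenberg \cite{Gri}. The use of a Weierstrass-type coefficient to destroy path-wise uniqueness goes back to Barlow \cite{Bar}.

The remaining sections are as follows:
\begin{itemize}
\item Section 2 fixes the notions of solution and explosion.
\item Section 3 proves the growth lemma for stochastic integrals on hyper-cubes.
\item Section 4 derives the two criteria and applies them to the wave equation.
\end{itemize}

\section{Notation and framework}

Let $k\ge2$. The relations $\x\le\y$ and $\x<\y$ in $\R^k$ are meant in every coordinate, $[\x,\y]$ is the corresponding box, and $\ti(\x)=x_1+\dots+x_k$. A \emph{line} is always parallel to a coordinate axis. A line $\ell$ in direction $i$ is parametrized by its $i$-th coordinate, $r\mapsto\ell(r)$. We write $|E|$ for Lebesgue measure, and $a\asymp b$ if $a/b$ is bounded above and below by positive constants.

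We treat two domains at once,
\[
\HH=[0,\infty)^k\quad\text{(Goursat problem)}\qquad\text{or}\qquad\HH=\{\x:\ti(\x)\ge0\}\quad\text{(Cauchy problem)}.
\]
In both cases $\x\in\HH$ and $\y\ge\x$ imply $\y\in\HH$, and the past $D_\x=\{\y\in\HH:\y\le\x\}$ is compact. For a continuous $\xi:\HH\to\R$ put
\[
\|\xi\|_\x=\sup_{D_\x}|\xi|+\sup_\ell\big(\text{total variation of $\xi$ along }\ell\cap D_\x\big).
\]
Let $W$ be a white noise on $\R^k$, so that its values on boxes are the increments of a Brownian sheet.

\begin{defn}
Let $\Phi:\HH\to\R^m$ be a continuous random field. For $\x\in\R^k$ let $\G_\x$ be the completed $\sigma$-field generated by the restrictions of $\Phi$ and $W$ to the complement of $\{\y:\y>\x\}$. We call $\Phi$ \emph{non-anticipating} if, for every $\x$, the restriction of $W$ to $\{\y:\y>\x\}$ is independent of $\G_\x$.
\end{defn}

Let $\phi$ be a continuous real function of such a field, extended by zero outside $\HH$. Fix a base point $\oo$ and a direction $i$. On $\{\y>\oo\}$ the noise $W$ is a space-time white noise for the filtration $(\G_{\oo+r\mathbf e_i})_{r\ge0}$, with $y_i$ as time, and $\phi$ is predictable. We call this the filtration in direction $i$. The It\^o integral $\int_E\phi\,dW$ over a bounded set $E\subset\{\y\ge\oo\}$ is then defined as in \cite{Wal}. It depends on neither $i$ nor $\oo$, because it is the limit in probability of the Riemann sums over grids in which $\phi$ is evaluated at the lower corner of each cell. We always use the continuous version of
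\begin{equation}\label{eq:ZAM}
Z(\x)=\int_{D_\x}\phi\,dW,\qquad\text{and we put}\qquad A(\x)=\int_{D_\x}\phi^2d\y,\qquad M(\x)=\sup_{D_\x}|Z|.
\end{equation}
Along every line, $Z$ is a continuous local martingale with bracket $A$. The fields $A$ and $M$ are continuous and non-decreasing in each variable.

\begin{defn}
Let $\xi$ and $f$ be deterministic and continuous. A \emph{solution} with datum $\xi$ is a non-anticipating field $Y$, on some probability space, such that
\begin{equation}\label{eq:main}
Y(\x)=\xi(\x)+\int_{D_\x}f(Y(\y))\,W(d\y),\qquad\x\in\HH.
\end{equation}
\emph{Path-wise uniqueness} holds if $Y=Y'$ whenever $(Y,Y')$ is a non-anticipating pair of solutions with the same datum and the same noise.
\end{defn}

If $f$ is Lipschitz, Picard iteration gives a unique solution, and $Y(\x)$ is a function of the noise in $D_\x$. We record two standard facts in the form we need.

\begin{lem}\label{lem:local}
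Let $f$ be Lipschitz and let $Y$ solve (\ref{eq:main}). Let
\[
Y'(\y)=\xi(\y)+\int_{D_\y}\phi'\,dW+\int_{D_\y}b
\]
be continuous, where $\phi'$ and $b$ are bounded on $D_\x$ and predictable in direction $1$. Then $Y=Y'$ on $D_\x$, almost surely on the event that $\phi'=f(Y')$ and $b=0$ on $D_\x$.
\end{lem}

\begin{proof}
Let $\rho$ be the infimum of those $r$ for which $|\phi'-f(Y')|+|b|$ has positive integral over $D_\x\cap\{y_1\le r\}$. By It\^o's isometry, the bounded function
\[
e(r)=\sup\big\{\E[|Y(\y)-Y'(\y)|^2;\,y_1\le\rho]:\y\in D_\x,\ y_1\le r\big\}
\]
satisfies $e(r)\le C\int_{-\infty}^re$. It vanishes for very negative $r$, so $e=0$.
\end{proof}

\begin{defn}
Let $f$ be locally Lipschitz, let $f_N(u)=f((-N)\vee u\wedge N)$, and let $Y^N$ be the solution with coefficient $f_N$. There is \emph{explosion in $D_\x$} if $\sup_{D_\x}|Y^N|\ge N$ for every integer $N$. The solution is \emph{global} if there is no explosion in any $D_\x$.
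\end{defn}

If there is no explosion in $D_\x$, then by Lemma \ref{lem:local} the fields $Y^N$ agree on $D_\x$ for all large $N$. We call their common value $Y$.

\begin{lem}\label{lem:weak}
Let $f$ be uniformly continuous. For each $\epsilon\in(0,1]$ there is a non-anticipating pair of solutions with data $\xi$ and $\xi+\epsilon$ and the same noise. The laws of these pairs together with the sheet are tight for locally uniform convergence. Every limit as $\epsilon\to0$ is a non-anticipating pair of solutions with datum $\xi$.
\end{lem}

\begin{proof}
Approximate $f$ uniformly by Lipschitz functions and solve the corresponding equations. The coefficients have uniform linear growth. The Burkholder and Gronwall inequalities therefore bound all moments locally uniformly, and Kolmogorov's criterion gives tightness. Independence passes to weak limits, so every limit is non-anticipating. By It\^o's isometry, the stochastic integrals are approximated in $L^2$ by their Riemann sums, uniformly along the sequence. These sums are continuous functions of the fields and the sheet, so the equations pass to the limit. The bounds are uniform in $\epsilon$, and the same argument applies as $\epsilon\to0$.
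\end{proof}

\begin{defn}
A \emph{gauge} is a continuous non-decreasing $g:[0,\infty)\to[0,\infty)$, positive on $(0,\infty)$, such that $g(2r)\le2^\beta g(r)$ for all $r$ and some $\beta>0$. Its \emph{length scale} is
\[
\delta(r)=\delta_g(r)=\big(r/g(r)\big)^{2/k}.
\]
\end{defn}

A noise of intensity $g(r)$ produces an increment of size $r$ on a cube of side $\delta(r)$. Note that $\delta(r)\asymp\int_r^{2r}\delta(s)\,ds/s$, so the integrals of the introduction converge together with the corresponding dyadic sums of $\delta$. Every non-zero concave modulus of continuity is a gauge.

\section{A growth lemma for stochastic integrals on hyper-cubes}

In this section $Z,A,M$ are as in (\ref{eq:ZAM}), and no equation is assumed. We begin by showing that the maximum cannot be large while the bracket is small. Recall that a continuous local martingale $m$ started at zero satisfies
\begin{equation}\label{eq:bern}
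\PP\big(\sup|m|\ge b,\ [m]_\infty\le a\big)\le2e^{-b^2/2a},
\end{equation}
also conditionally on the initial $\sigma$-field.

\begin{lem}\label{lem:max}
There are $c,C>0$, depending only on $k$, with the following properties.

(a) For $\oo\le\x$ and $a,b>0$,
\[
\PP\Big(\sup_{\y\in[\oo,\x]}\Big|\int_{[\oo,\y]}\phi\,dW\Big|>b,\ \int_{[\oo,\x]}\phi^2\le a\ \Big|\ \G_\oo\Big)\le Ce^{-cb^2/a}.
\]

(b) Let $\ell$ be a line, $r_0<r_1$, and $\tau=r_1\wedge\inf\{r\ge r_0:M(\ell(r))\ge\frac12\}$. For $r\ge0$ and $a>0$,
\[
\PP\big(M(\ell(\tau+r))\ge1,\ A(\ell(\tau+r))<a\big)\le Ce^{-c/a}.
\]
\end{lem}

\begin{proof}
(a) Write $Z_\oo(\y)=\int_{[\oo,\y]}\phi\,dW$. For $0\le i\le k$ let $N_i$ be the maximum of $|Z_\oo|$ over the face $F_i=\{\y\in[\oo,\x]:y_j=x_j\text{ for }j\le i\}$, and put $b_i=b(k+1-i)/(k+1)$. If $N_0>b$, then either $|Z_\oo(\x)|>b_k$, or $N_{i-1}>b_{i-1}$ and $N_i\le b_i$ for some $i\ge1$. The first case is covered by (\ref{eq:bern}).

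In the second case work in direction $i$. Stop at the first $r$ for which the maximum of $|Z_\oo|$ over $F_{i-1}\cap\{y_i=r\}$ reaches $b_{i-1}$. At this time choose, from a fixed countable dense family of lines in $F_{i-1}$ in direction $i$, the first one on which $|Z_\oo|>(b_{i-1}+b_i)/2$. From then on, $Z_\oo$ along the chosen line is a local martingale with bracket at most $\int_{[\oo,\x]}\phi^2$. It must move by at least $b/(2k+2)$ before the line reaches $F_i$. Now apply (\ref{eq:bern}) again.

(b) If $M(\ell(\tau))>\frac12$, then $\tau=r_0$, and we apply (a) at the point $\ell(r_0)$. Consider the other case. Let $i$ be the direction of $\ell$, and take $\oo$ below all the sets involved. Let $\tau_n\downarrow\tau$ be bounded stopping times with finitely many values. On the event in question, for all large $n$,
\[
M(\ell(\tau_n))<\tfrac23,\qquad M(\ell(\tau_n+r))\ge1,\qquad A(\ell(\tau_n+r))<a.
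\]
Let $\oo_s$ be $\oo$ with its $i$-th coordinate replaced by $s$. On $\{\tau_n=s\}\in\G_{\oo_s}$, the first two inequalities force $|Z_{\oo_s}|>\frac13$ somewhere in $[\oo_s,\ell(s+r)]$. Apply (a), sum over $s$, and use Fatou's lemma.
\end{proof}

Fix a cube $Q=[\x_*,\x^*]\subset\HH$ and a deterministic continuous field $\zeta$, and put $V=\zeta+Z$. The next lemma says that, along a line, little of the bracket is accumulated while $V$ is small.

\begin{lem}\label{lem:occ}
Suppose $\|\zeta\|_{\x^*}\le C_0$. Follow a line $\ell$ that meets $Q$, from its entrance into $\HH$ until the first time $T$ at which $|Z|=2$ or $\ell$ leaves $Q$. There is a random variable $B_\ell$ such that
\[
1+A(\ell(T))\le B_\ell,\qquad\int^T1_{\{|V(\ell(r))|\le\epsilon\}}\,dA(\ell(r))\le2B_\ell\sqrt\epsilon\quad\text{for all }\epsilon\in(0,1],
\]
and $\E B_\ell^p\le C(p,C_0)$ for every $p<\infty$.
\end{lem}

\begin{proof}
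The stopped martingale is bounded by $2$, so by Burkholder's inequality all moments of $A(\ell(T))$ are bounded. Call the integral in the statement $I(\epsilon)$. Let $F'(u)=(-1)\vee(u/\epsilon)\wedge1$. It\^o's formula along $\ell$ shows that $I(\epsilon)/2\epsilon$ equals the increment of $F(V)$ minus $\int^TF'(V)\,d\zeta+\int^TF'(V)\,dZ$. Since $|F'|\le1$, we get $\|I(\epsilon)\|_{L^p}\le C(p,C_0)\epsilon$. Take
\[
B_\ell=1+A(\ell(T))+\sum_{m\ge0}2^{m/2}I(2^{-m}).\qedhere
\]
\end{proof}

We come to the main estimate. It says that if $|\phi|$ is comparable to $g(|V|)$, then $M$ doubles from $U$ to $2U$ over an average distance of at most $C\delta(U)$. The lower bound on $|\phi|$ is only needed after integration. The numbers $p_m$ below measure its failure, and they vanish if $g(|V|)^2\le C_0\phi^2$.

\begin{thm}[Growth lemma]\label{thm:growth}
Let $g$ be a gauge, let $Q$ have side $R$, and let $U_m=2^mU_0$ with $U_0>0$. Assume that
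\[
|\phi|\le C_0\,g(|V|)\ \text{ on }D_{\x^*},\qquad\|\zeta\|_{\x^*}\le C_0U_0,
\]
and put
\[
p_m=\sup_{\x\in Q}\PP\Big(M(\x)<2U_m,\ \int_{D_\x}g(|V|)^2>C_0\big(A(\x)+U_m^2\big)\Big).
\]
There is $C=C(k,\beta,C_0)$ such that for every $n\ge1$,
\begin{equation}\label{eq:growth}
\PP\big(M(\x^*)<U_n\big)\le\frac32\PP\big(M(\x_*)<U_0\big)+C\sum_{m=0}^{n-1}\Big[\frac{\delta(U_m)}R+\Big(1+\frac R{\delta(U_m)}\Big)^kp_m\Big].
\end{equation}
If moreover $|\zeta|\ge2U_0$ on a subset of $D_{\x_*}$ of volume $\kappa>0$, then
\begin{equation}\label{eq:start}
\PP\big(M(\x_*)<U_0\big)\le p_0+2C_0\,\delta(U_0)^k/\kappa.
\end{equation}
\end{thm}

\begin{proof}
Stopping $Z$ along a line when $|Z|$ reaches $U_0$ gives
\[
\PP\big(M(\x_*)<U_0,\ A(\x_*)+U_0^2\ge a\big)\le2U_0^2/a.
\]
Under the assumption of (\ref{eq:start}), $M(\x_*)<U_0$ implies $\int_{D_{\x_*}}g(|V|)^2\ge\kappa g(U_0)^2$. Taking $a=\kappa g(U_0)^2/C_0$ proves (\ref{eq:start}).

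For $m\ge-1$ let $v_m=\E|\{\x\in Q:U_m\le M(\x)<2U_m\}|$. We will prove that, for $m\ge0$,
\begin{equation}\label{eq:band}
v_m\le\tfrac13v_{m-1}+CR^{k-1}\delta(U_m)+CR^k\big(1+R/\delta(U_m)\big)^kp_m.
\end{equation}
Summing, we find that $v_0+\dots+v_{n-1}$ is at most $\frac12v_{-1}$ plus $\frac32$ times the sum of the error terms. Hence $\E|Q\cap\{M<U_n\}|$ is at most $\frac32\E|Q\cap\{M<U_0\}|$ plus the same errors. Since $M(\x_*)\le M\le M(\x^*)$ on $Q$, division by $R^k$ gives (\ref{eq:growth}).

To prove (\ref{eq:band}), measure $Z$ and $\zeta$ in units of $U_m$, lengths in units of $\delta(U_m)$, and $\phi$ and $g$ in units of $g(U_m)$. By the scaling of white noise this preserves the hypotheses. We may thus assume that $U_m=g(1)=1$, that $\|\zeta\|_{\x^*}\le C_0$, and that $Q$ has side $N=R/\delta(U_m)$. Then $g(\epsilon)\ge(\epsilon/2)^\beta$ for $\epsilon\le1$, and $|\phi|\le C$ on $D_\x$ whenever $\x\in Q$ and $M(\x)<2$. Put
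\[
\mathcal B=Q\cap\{1\le M<2\},\qquad\mathcal B'=Q\cap\{\tfrac12\le M<1\}.
\]
The claim becomes
\begin{equation}\label{eq:band1}
\E|\mathcal B|\le\tfrac13\E|\mathcal B'|+CN^{k-1}+CN^k(1+N)^kp_m.
\end{equation}
This is trivial for $N\le1$, so let $N>1$. The proof has three steps.

\smallskip
$(1)$ \emph{A pointwise inequality.} Let $\x\in\mathcal B$. Let $\ell_i$ be the line through $\x$ in direction $i$, and set
\[
B_i=B_{\ell_i},\qquad\alpha=A(\x)\wedge1,\qquad q_i(\x)=\int_{\ell_i\cap D_\x}g(|V|)^2\,dr,\qquad\nu=4\beta+1.
\]
We claim that, with indices modulo $k$,
\begin{equation}\label{eq:point}
q_{i+1}(\x)\ge c\,(\alpha/B_i)^\nu\qquad\text{for at least one }i.
\end{equation}
We may assume $\alpha>0$. Let $\epsilon_i=(\alpha/(4kB_i))^2$ and
\[
S_i=\{r:\ell_i(r)\in D_\x,\ |V(\ell_i(r))|>\epsilon_i\}.
\]
Let $\mu$ be the measure $\phi^2d\y$ on $D_\x$. Its total mass is $A(\x)$ and its $i$-th marginal is $dA(\ell_i(r))$, $r\le x_i$. Since $M(\x)<2$, Lemma \ref{lem:occ} gives $\mu(y_i\notin S_i)\le\alpha/2k$. The density of $\mu$ is bounded, so
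\[
\alpha/2\le\mu(S_1\times\dots\times S_k)\le C\prod_i|S_i|.
\]
Also $q_i(\x)\ge g(\epsilon_i)^2|S_i|\ge c(\alpha/B_i)^{4\beta}|S_i|$. Therefore $\prod_iq_{i+1}(\x)\ge c\prod_i(\alpha/B_i)^\nu$, and (\ref{eq:point}) follows. Let $E_i$ be the set of points of $\mathcal B$ at which (\ref{eq:point}) holds with index $i$.

\smallskip
$(2)$ \emph{Decomposition into tubes.} Consider the closed unit cubes inside $Q$ of the grid based at $\x_*$. They cover $Q$ up to volume $kN^{k-1}$. Let $\mathcal B^\circ$ be the union of those contained in $\mathcal B$. If a cube meets $\mathcal B$ and is not contained in it, then $M$ crosses the level $1$ or the level $2$ between its lower and upper corners. As $M$ is monotone, this happens at most twice on each chain of cubes in direction $(1,\dots,1)$. There are at most $kN^{k-1}$ chains, so
\begin{equation}\label{eq:bdry}
|\mathcal B\setminus\mathcal B^\circ|\le3kN^{k-1}.
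\end{equation}
Let $\Omega_0$ be the event that $\int_{D_\x}g(|V|)^2\le C_0(A(\x)+1)$ at all grid vertices $\x\in Q$ with $M(\x)<2$. Then $\PP(\Omega_0^c)\le(1+N)^kp_m$.

Fix $i$ and a column of grid cubes in direction $i$. By monotonicity, the cubes of this column that are contained in $\mathcal B$ are consecutive. If there are any, they form a box $\mathcal T$ with unit cross-section and random length $L\ge1$. The upper corner $\x^{\mathcal T}$ of $\mathcal T$ lies on the upper edge $\ell^*$ of the column, which is a deterministic line. Since $k\ge2$, the direction $i+1$ differs from $i$, and $\mathcal T$ has width one in that direction. By Fubini's theorem, on $\Omega_0$,
\begin{equation}\label{eq:tube}
\int_{\mathcal T}q_{i+1}(\x)\,d\x\le\int_{D_{\x^{\mathcal T}}}g(|V|)^2\le C_0B_{\ell^*}.
\end{equation}
The point is that this bound does not grow with $L$.

\smallskip
$(3)$ \emph{The volume of $E_i$ in a tube.} Let $\eta=1/(5k)$ and $\theta=1/(4\nu)$. We write $\int d\ell$ for the integral over the lines in direction $i$ of the column. It has total mass one. Each point of $E_i\cap\mathcal T$ is of at least one of three types.

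\emph{Points with $B_i>L^\theta$.} Their volume is at most
\[
\int L\,1_{\{B_\ell^{4\nu}>L\}}\,d\ell\le\int B_\ell^{4\nu}\,d\ell.
\]

\emph{Points with $B_i\le L^\theta$ and $A\ge L^{-\theta}$.} By (\ref{eq:point}), they satisfy $q_{i+1}\ge cL^{-1/2}$. By (\ref{eq:tube}), on $\Omega_0$ their volume is at most
\[
CL^{1/2}B_{\ell^*}\le\eta L+CB_{\ell^*}^2.
\]

\emph{Points with $A<L^{-\theta}$.} Consider these on one line $\ell$ of the column, and let $L_\ell$ be the length of $\ell\cap(\mathcal B\cup\mathcal B')$. If $L\le\eta L_\ell$, their length is at most $\eta L_\ell$. Otherwise take $\tau$ from Lemma \ref{lem:max}(b), with $[r_0,r_1]$ parametrizing $\ell\cap Q$. Each of the points has the form $\ell(\tau+r)$ with $0\le r\le L_\ell<L/\eta$. Their length is then at most
\[
J_\ell=\int_0^\infty1\big\{M(\ell(\tau+r))\ge1,\ A(\ell(\tau+r))<(\eta r)^{-\theta}\big\}\,dr.
\]
By that lemma, $\E J_\ell\le C\int_0^\infty e^{-c(\eta r)^\theta}dr\le C$.

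Adding the three bounds, on $\Omega_0$ we have
\[
|E_i\cap\mathcal T|\le\eta L+\eta\int L_\ell\,d\ell+\Big(CB_{\ell^*}^2+\int(B_\ell^{4\nu}+J_\ell)\,d\ell\Big),
\]
and the last bracket has expectation at most $C$. Sum over the columns, of which there are at most $N^{k-1}$ in each direction, and then over $i$. Together with (\ref{eq:bdry}) this gives
\[
\E|\mathcal B|\le\tfrac15\E|\mathcal B|+\tfrac15\big(\E|\mathcal B|+\E|\mathcal B'|\big)+CN^{k-1}+N^k\PP(\Omega_0^c).
\]
Rearranging yields (\ref{eq:band1}).
\end{proof}

\section{Differential equations driven by the Brownian sheet}

We now return to equation (\ref{eq:main}). Applied at high levels, the growth lemma produces explosion. Applied at low levels, it separates solutions that start together.

\begin{thm}\label{thm:explosion}
Let $f$ be locally Lipschitz, $\xi$ continuous and $g$ a gauge. Put
\[
I_\infty=\int_1^\infty\Big(\frac r{g(r)}\Big)^{2/k}\frac{dr}r.
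\]

(a) Suppose that $I_\infty=\infty$, that $g(r)/r$ is non-decreasing for large $r$, and that $|f(u)|\le Cg(|u|)$ for large $|u|$. Then the solution is almost surely global.

(b) Suppose that $I_\infty<\infty$ and that $|f(u)|\asymp g(|u|)$ for large $|u|$. Let $\x^*$ be an interior point of $\HH$ such that $\|\xi\|_{\x^*}<\infty$ and $f(\xi)\not\equiv0$ on $D_{\x^*}$. Then explosion in $D_{\x^*}$ has positive probability.

(c) Suppose that $I_\infty<\infty$, that $cg(|u|)\le|f(u)|\le Cg(|u|)$ for all $u$, that $\sup_\x\|\xi\|_\x<\infty$, and that $f(\xi)\not\equiv0$. Then almost surely the solution is not global.
\end{thm}

The condition $f(\xi)\not\equiv0$ cannot be dropped, since otherwise $Y=\xi$ is the solution.

\begin{proof}
(a) Fix $\x$ and $p>2k$, and let $\lambda_n=g(2^n)/2^n$. The series $\sum\lambda_n^{-2/k}$ diverges. It still diverges when restricted to $\mathcal N=\{n\ge n_0:\lambda_n\le n^k\}$, where $n_0$ is large. Divide $[0,\infty)$ into consecutive intervals indexed by the $n\in\mathcal N$ in increasing order, the one with index $n$ having length $\lambda_n^{-2/k}/K$. The constant $K$ is chosen below. Let $n(t)$ be the index of the interval containing $t$.

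Let $Y'$ solve the Lipschitz equation with integrand $\phi'(\y)=f_{2^{n(\ti(\y))}}(Y'(\y))$. Then $|\phi'|\le C\lambda_{n(\ti(\y))}(1+|Y'|)$. Put
\[
\Gamma(t)=\int_0^t\lambda_{n(r)}^{2/k}\,dr,\qquad m(t)=\sup\big\{\|1+|Y'(\y)|\|_{L^p}^2:\y\in D_\x,\ \ti(\y)\le t\big\}.
\]
The Burkholder and Minkowski inequalities give
\begin{equation}\label{eq:mom}
m(t)\le C_1+C_2\int_0^t(t-r)^{k-1}\Gamma'(r)^km(r)\,dr,
\end{equation}
with constants independent of $K$ and $n_0$. Since $\Gamma$ is convex, $(t-r)\Gamma'(r)\le\Gamma(t)-\Gamma(r)$. Hence
\[
\int_0^t(t-r)^{k-1}\Gamma'(r)^ke^{K\Gamma(r)}dr\le(k-1)!\,K^{-k}e^{K\Gamma(t)}.
\]
Choose $K$ with $C_2(k-1)!K^{-k}\le\frac12$. Then $m\le2C_1e^{K\Gamma}$.

Up to the end of the interval with index $n$ we have $K\Gamma\le n$, and so $\|\phi'\|_{L^p}\le Cn^ke^{n/2}$. Kolmogorov's criterion gives
\[
\E\sup\big\{|Y'(\y)|:\y\in D_\x,\ n(\ti(\y))\le n\big\}\le Cn^ke^{n/2}.
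\]
Thus $|Y'(\y)|<2^{n(\ti(\y))}$ on all of $D_\x$, outside an event of probability at most $C\sum_{n\ge n_0}n^k(\sqrt e/2)^n$. When this bound on $Y'$ holds, Lemma \ref{lem:local} excludes explosion in $D_\x$. Let $n_0\to\infty$.

\smallskip
For (b) and (c), consider the equation with a datum $\zeta$. Let $M(\x)=\sup_{D_\x}|Y-\zeta|$, with $M(\x)=\infty$ in case of explosion in $D_\x$. In case (b) we replace $g$ by $g\vee g(1)$, so that $|f|\le Cg(|\cdot|)$ and $g(|\cdot|)^2\le C(f^2+1)$ on $\R$, and we only use levels $U_0\ge1$.

Apply Theorem \ref{thm:growth} to $V=Y^N$ with $N>\|\zeta\|_{\x^*}+U_n$. The truncation is inactive on all the events that occur in that theorem. So $p_m=0$ for $m<n$ if $C_0$ is large enough, depending on $f$ and $g$, and in case (b) also on $|D_{\x^*}|$. Letting $n\to\infty$, we obtain
\begin{equation}\label{eq:life}
\PP\big(M(\x^*)<\infty\big)\le\frac32\PP\big(M(\x_*)<U_0\big)+\frac CR\int_{U_0}^\infty\delta(r)\frac{dr}r
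\end{equation}
whenever $\|\zeta\|_{\x^*}\le C_0U_0$. The bound (\ref{eq:start}) holds as well, with $p_0=0$.

\smallskip
(c) Take $\zeta=\xi$ and an interior point $\x_*$ with $f(\xi)\not\equiv0$ on $D_{\x_*}$. For fixed $U_0$ the constant in (\ref{eq:life}) does not depend on $R$. Letting $R\to\infty$ and then $U_0\to0$, we see that the solution is global with probability at most $\frac32\PP(M(\x_*)=0)$. On $\{M(\x_*)=0\}$ we have $Y=\xi$ on $D_{\x_*}$, and the bracket $\int_{D_{\x_*}}f(Y)^2$ vanishes almost surely. So this event is null.

\smallskip
(b) We push the solution to a high level by a change of measure in a thin slab. Suppose that almost surely there is no explosion in $D_{\x^*}$. Then $f(Y)\not\equiv0$ there, since $f(Y)\equiv0$ would imply $Y=\xi$. By continuity there are a closed cube $O$ in the interior of $D_{\x^*}$ and positive numbers $c_0,\pi_0,N_0$ such that
\begin{equation}\label{eq:seed}
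\PP\big(|Y^{N_0}|<N_0\text{ on }D_{\x^*},\ |f(Y^{N_0})|>c_0\text{ on }O\big)\ge\pi_0.
\end{equation}
Let $\mathbf z$ be the upper corner of $O$, and choose a cube $Q=[\x_*,\x^*]$ with $\mathbf z<\x_*$. Let $a$ be the value of $\ti$ at the center of $O$. For small $h>0$ put
\[
\Sigma=O\cap\{a\le\ti\le a+h\},\qquad\chi(\x)=|\Sigma\cap D_\x|/|\Sigma|.
\]
The field $\chi$ is non-decreasing, takes values in $[0,1]$, and equals one on $[\mathbf z,\x_*]$. On $\{\ti\le a+h\}$ it is at most $Ch^{k-1}$.

Let $U_0\ge1\vee\|\xi\|_{\x^*}$ and $\zeta=\xi+3U_0\chi$. Denote the truncated solutions with datum $\zeta$ by $\tilde Y^N$. We have $\|\zeta\|_{\x^*}\le7U_0$, and $|\zeta|\ge2U_0$ on $[\mathbf z,\x_*]$. Also $\delta(r)\to0$ as $r\to\infty$. By (\ref{eq:life}) and (\ref{eq:start}) we can fix $U_0$ so large that, for every $h$, the equation with datum $\zeta$ explodes in $D_{\x^*}$ with probability at least $1-\pi_0/4$.

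Now let $h\to0$. Since $k\ge2$, the difference $\zeta-\xi$ tends to zero uniformly on $D_{\x^*}\cap\{\ti\le a+h\}$. By Gronwall's inequality and Kolmogorov's criterion, so does $\tilde Y^{N_0}-Y^{N_0}$, in probability. By (\ref{eq:seed}) we can fix $h$ such that
\[
G=\big\{|\tilde Y^{N_0}|<N_0\text{ on }D_{\x^*}\cap\{\ti\le a+h\},\ |f(\tilde Y^{N_0})|>c_0\text{ on }\Sigma\big\}
\]
has probability at least $\pi_0/2$. On $G$ we have $\tilde Y^N=\tilde Y^{N_0}$ on $\Sigma$ for all $N\ge N_0$. Define
\[
\vartheta=\frac{3U_0}{|\Sigma|}\,1_\Sigma\,\frac{f(\tilde Y^{N_0})}{f(\tilde Y^{N_0})^2\vee c_0^2},\qquad\tilde W(d\y)=W(d\y)+\vartheta(\y)\,d\y.
\]
The field $\vartheta$ is bounded. By Girsanov's theorem in direction $1$, $\tilde W$ is a white noise under an equivalent probability measure. Moreover
\[
\tilde Y^N(\y)=\xi(\y)+\int_{D_\y}f_N(\tilde Y^N)\,d\tilde W+\int_{D_\y}\Big(\frac{3U_0}{|\Sigma|}1_\Sigma-f_N(\tilde Y^N)\vartheta\Big),
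\]
and on $G$ the last integrand vanishes for $N\ge N_0$. By Lemma \ref{lem:local}, on $G$ the fields $\tilde Y^N$ are the truncated solutions with datum $\xi$ and noise $\tilde W$. They explode in $D_{\x^*}$ on a subset of $G$ of positive probability. This is a contradiction.
\end{proof}

We turn to uniqueness.

\begin{thm}\label{thm:unique}
Let $\omega$ be a non-zero concave modulus of continuity. Put
\[
I_0=\int_0^1\Big(\frac r{\omega(r)}\Big)^{2/k}\frac{dr}r.
\]

(a) If $I_0=\infty$, path-wise uniqueness holds for every continuous $\xi$ and every $f$ with $|f(u)-f(u')|\le C\omega(|u-u'|)$.

(b) If $I_0<\infty$, the equation with $f(u)=\omega(|u|)$ and $\xi=0$ has, besides zero, a solution such that $\sup_{D_\x}|Y|>0$ almost surely for every interior point $\x$ of $\HH$.

(c) If $I_0<\infty$, there is a bounded $f\ge1$ with $|f(u)-f(u')|\le C\omega(|u-u'|)$ and the following property. For every locally Lipschitz $\xi$ there is a non-anticipating pair of solutions, with datum $\xi$ and the same noise, such that $\sup_{D_\x}|Y-Y'|>0$ almost surely for every interior point $\x$ of $\HH$.
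\end{thm}

\begin{proof}
(a) Since $f$ grows at most linearly, stopping in direction $1$ and Gronwall's inequality show that solutions have locally bounded second moments. For a pair of solutions and a fixed $\x$, let
\[
m(t)=\sup\big\{\E|Y(\y)-Y'(\y)|^2:\y\in D_\x,\ \ti(\y)\le t\big\}.
\]
Concavity gives $\omega(r)\le\omega(s)(1+r/s)$, so $\E X^2\le s^2$ implies $\E\,\omega(|X|)^2\le4\omega(s)^2$. By It\^o's isometry,
\[
m(t)\le w(t):=C\int_0^t(t-r)^{k-1}\omega\big(\sqrt{m(r)}\big)^2dr.
\]
Extend $w$ by zero to $t<0$. On $(-\infty,t]$ we have $0\le w\le w(t)$ and $0\le w^{(k)}\le C\omega(\sqrt{w(t)})^2$. The Landau--Kolmogorov inequality on a half-line reads $\|w'\|_\infty\le C\|w\|_\infty^{1-1/k}\|w^{(k)}\|_\infty^{1/k}$. It shows that $z=\sqrt w$ satisfies $z'\delta_\omega(z)/z\le C$ wherever $z>0$. Since $z(0)=0$ and $I_0=\infty$, we conclude that $z=0$.

\smallskip
(b) Fix an interior point $\x^*$ and a cube $Q=[\x_*,\x^*]$ in the interior of $\HH$. Let $V=\epsilon+Z$ be a solution with constant datum $\epsilon$, given by Lemma \ref{lem:weak}. Here $\epsilon$ runs through the negative powers of two. Apply Theorem \ref{thm:growth} with $g=\omega$, $\zeta=\epsilon$ and $U_0=\epsilon/2$. All $p_m$ vanish. For every sufficiently small power of two $U$ and every $\epsilon\le U$, (\ref{eq:growth}) and (\ref{eq:start}) give
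\begin{equation}\label{eq:sep}
\PP\Big(\sup_{D_{\x^*}}|V-\epsilon|<U\Big)\le C\int_0^U\delta_g(r)\frac{dr}r,
\end{equation}
where $C$ depends on neither $\epsilon$ nor $U$. The condition $\sup|\cdot|<U$ is open, so the bound is inherited by any weak limit as $\epsilon\to0$. By Lemma \ref{lem:weak}, such a limit is a solution with datum zero. Now let $U\to0$.

\smallskip
(c) The proof has two steps. We construct $f$, and then show that its increments are as large as their upper bound once they are averaged along a solution.

$(1)$ \emph{The coefficient.} Let $K=4^k$. The function $\lambda(r)=\omega(r)/r$ is non-increasing and tends to infinity at zero. For $j\ge0$ let $m_j$ be the least integer $n\ge0$ with $\lambda(2^{-n})\ge K^j$. Since $16^{-j}=(K^j)^{-2/k}$,
\[
\sum_j16^{-j}m_j=\sum_{n\ge0}\ \sum_{j:K^j>\lambda(2^{-n})}16^{-j}\le C\sum_{n\ge0}\lambda(2^{-n})^{-2/k}<\infty.
\]
Put $h_j=2^{-m_j-4^j}$ and
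\[
g(r)=\sum_{j\ge0}K^j(r\wedge h_j),\qquad f(u)=1+\sum_{j\ge0}K^jh_j\big(1+\cos(2\pi u/h_j)\big).
\]
Then $g$ is a bounded concave gauge, $f$ is bounded, $f\ge1$, and $|f(u)-f(u')|\le2\pi g(|u-u'|)$.

For $0<r\le h_0/2$ define $j(r)$ by $h_{j(r)+1}<2r\le h_{j(r)}$. Because $h_{j+1}/h_j\le2^{-3\cdot4^j}$, we have
\begin{equation}\label{eq:g}
g(r)\asymp K^{j(r)}r,\qquad g(sr)\le C\sqrt s\,g(r)\quad(0<s\le1).
\end{equation}
As $K^{j(r)}\le\lambda(r)$, it follows that $g\le C\omega$. It also follows that $\delta_g(r)\asymp16^{-j(r)}$, so
\[
\int_0^{h_0/2}\delta_g(r)\frac{dr}r\le C\sum_j16^{-j}(m_{j+1}+4^{j+1})<\infty.
\]

Let $(Y,Y')$ be a pair of solutions with data $\xi$ and $\xi+\epsilon$. Put
\[
V=Y'-Y=\epsilon+Z,\qquad\phi=f(Y+V)-f(Y).
\]
Then $|\phi|\le2\pi g(|V|)$. Take $Q$ as in (b). We claim that there is $C_0$ such that, for all small $U$, all $\epsilon\le2U$ and all $\x\in Q$,
\begin{equation}\label{eq:avg}
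\PP\Big(M(\x)<2U,\ \int_{D_\x}g(|V|)^2>C_0(A(\x)+U^2)\Big)\le C\delta_g(U)^{k+1}.
\end{equation}
Given this, the terms containing $p_m$ in Theorem \ref{thm:growth} are at most $C\delta_g(U_m)$. So (\ref{eq:sep}) holds, and we finish as in (b).

$(2)$ \emph{Proof of (\ref{eq:avg}).} On $\{M(\x)<2U\}$ we have $|V|\le4U$ on $D_\x$. Let $J=j(4U)$ and $\Lambda=K^J\asymp g(U)/U$. Let $j_0$ be a constant to be chosen, and put $h=h_{J-j_0}$. Since $h\le2^{-4^{J-j_0}}$, this number is smaller than any given negative power of $\Lambda$ when $U$ is small.

Let $f_1$ be the sum of the terms with $j\ge J-j_0$ in the series for $f$. It has period $h$. Put $\Psi(u,d)=(f_1(u+d)-f_1(u))^2$. For $|d|\le4U$, the mean of $\Psi$ over a period in $u$ is
\[
\bar\Psi(d)=2\sum_{j\ge J-j_0}K^{2j}h_j^2\sin^2(\pi d/h_j)\ge c\,g(|d|)^2.
\]
The inequality follows by keeping only the term $j=j(|d|)\ge J$. The function $f-f_1$ has Lipschitz constant at most $CK^{J-j_0}$. So wherever $|V|\le4U$,
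\begin{equation}\label{eq:low}
\phi^2\ge\tfrac12\Psi(Y,V)-CK^{-2j_0}g(|V|)^2.
\end{equation}

Let $I\subset D_\x$ be a segment of length $h$ in direction $1$, at distance at least $\Lambda^{-3}$ from $\partial\HH$. Along $I$, the derivative of the bracket $[Y]$ at a point $\y$ is the integral of $f(Y)^2$ over the face of $D_\y$ with first coordinate $y_1$. Since $1\le f\le C$ and $h\le\Lambda^{-3}$, this derivative is comparable on $I$ to a deterministic number $s_I$ with $c\Lambda^{-3k}\le s_I\le C$.

Work on the event that $M<2U$ at the start of $I$, and let $d$ be the value of $V$ there. Choose $F$ with $F''=\Psi(\cdot,d)-\bar\Psi(d)$ and $F'(0)=0$. By periodicity $|F'|\le Chg(U)^2$. It\^o's formula then shows that $R_I=\int_IF''(Y)\,d[Y]$ satisfies $\E|R_I|\le Ch^{3/2}g(U)^2$. Since $\Psi\ge0$,
\[
\int_I\Psi(Y,d)\,dr\ge\frac c{s_I}\int_I\Psi(Y,d)\,d[Y]\ge c\,h\,g(|d|)^2-C\Lambda^{3k}|R_I|.
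\]

Next we replace $d$ by $V$. Until $M$ reaches $2U$, the bracket of $V$ grows along $I$ at rate at most $Cg(U)^2$. So the stopped process satisfies $\E\sup_I|V-d|\le CU\Lambda\sqrt h$. Replacing $d$ by $V$ changes $\Psi(Y,d)$ and $g(|d|)^2$ by at most $Cg(U)g(|V-d|)$. By Jensen's inequality and (\ref{eq:g}), this has mean at most $Cg(U)^2\Lambda^{1/2}h^{1/4}$.

Disjoint segments of this kind cover $D_\x$ up to a set of volume $C\Lambda^{-3}$. That set contributes at most $CU^2$ to $\int g(|V|)^2$. Integrating over the segments, we obtain on $\{M(\x)<2U\}$
\[
\int_{D_\x}\Psi(Y,V)\ge c\int_{D_\x}g(|V|)^2-CU^2-e,\qquad e\ge0,\quad\E e\le CU^2\Lambda^{3k+2}h^{1/4}.
\]
Here $c$ does not depend on $j_0$. Fix $j_0$ so large that the last term of (\ref{eq:low}) can be absorbed. Then $\int_{D_\x}g(|V|)^2\le C(A(\x)+U^2+e)$. Finally $\PP(e>U^2)\le C\Lambda^{3k+2}h^{1/4}\le C\delta_g(U)^{k+1}$, which proves (\ref{eq:avg}).
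\end{proof}

The modulus equal to $r(\log(1/r))^k$ near zero has $I_0<\infty$. So the coefficient in (c) can be taken H\"older continuous of every order below one.

We conclude with the wave equation (\ref{eq:wave}), in mild form, with initial position $u_0$ and initial velocity $u_1$. On the circle $\mathbb T$, let $T_\infty$ be the limit as $N\to\infty$ of the first times at which $\sup_x|u(t,x)|\ge N$.

\begin{cor}\label{cor:wave}
(a) Let $\sigma$ be locally Lipschitz with $|\sigma(u)|\asymp g(|u|)$ for large $|u|$, where $g$ is a gauge and $g(r)/r$ is eventually non-decreasing. Let $(u_0,u_1)\in H^1(\mathbb T)\times L^2(\mathbb T)$ with $\sigma(u_0)\not\equiv0$. If $\int_1^\infty dr/g(r)=\infty$, then $T_\infty=\infty$ almost surely. Otherwise $\PP(T_\infty\le t)>0$ for every $t>0$.

(b) On the real line, let $\sigma(u)=|u|^\gamma$ with $\gamma>1$. Let $u_0',u_1\in L^1(\R)$ and $(u_0,u_1)\ne(0,0)$. Then almost surely the solution explodes in some backward light cone.

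(c) On the real line, path-wise uniqueness holds for all $\sigma$ with modulus of continuity $C\omega$ if and only if $\int_0^1dr/\omega(r)=\infty$. The same is true within the class of bounded $\sigma\ge1$. For $\sigma(u)=|u|^\gamma$ with $0<\gamma<1$ and zero data, uniqueness in law fails too.
\end{cor}

\begin{proof}
In the coordinates $\x=(t+x,t-x)/\sqrt2$, the mild equation on the line is (\ref{eq:main}) with $k=2$, $\HH=\{\ti\ge0\}$, $f=\sigma/2$ and
\[
\xi=\frac{u_0(x-t)+u_0(x+t)}2+\frac12\int_{x-t}^{x+t}u_1.
\]
The variation of $\xi$ along a characteristic in $D_\x$ is at most the integral of $|u_0'|+|u_1|$ over the base of $D_\x$. So (b) follows from Theorem \ref{thm:explosion}(c), and (c) follows from Theorem \ref{thm:unique}.

Part (c) also holds for the usual notion of solution, in which only adaptedness in $t$ is required. Indeed, the proof of uniqueness used only stopping and It\^o's isometry, which are available in the variable $t$. The counterexamples are limits of solutions of Lipschitz equations, so their past up to any time $t$ is independent of the later noise.

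On the circle, the equation in a cone whose base is shorter than the circle is the same as on the line. There are arbitrarily low cones in which $\sigma(\xi)\not\equiv0$, so Theorem \ref{thm:explosion}(b) gives the second half of (a). On a bounded time interval, the periodic wave kernel is a sum of boundedly many kernels of the line. Hence (\ref{eq:mom}) and the Kolmogorov bound hold on $[0,T]\times\mathbb T$, and the proof of Theorem \ref{thm:explosion}(a) gives the first half.
\end{proof}

\begin{rem}
Two questions are not settled here. Our proof of explosion uses an upper bound on $|f|$ by the gauge, and we have not shown that the lower bound alone suffices. On the circle we prove explosion with positive probability, and not with probability one. The obstacle is that the martingale property along a characteristic is lost once its past wraps around the circle.
\end{rem}

\end{document}
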